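\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bb}{\mathbf b}
\newcommand{\bmax}{\mathbf b_{\max}}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\tW}{\widetilde W}
\newcommand{\af}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\pa}[1]{\langle #1\rangle}

\title[Grothendieck's conjecture at parahoric level]{Grothendieck's conjecture for Newton strata in deformation spaces with parahoric level structure}
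\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the parahoric levels at which the Newton strata in deformation spaces of local shtukas satisfy Grothendieck's conjecture, together with the dimension formula and the closure relations known at hyperspecial level. For an arbitrary reductive group, we show that these properties are equivalent to one inequality for the dimension of the basic affine Deligne--Lusztig variety. We then list all cases in which this inequality holds, provided that a $\mu$-ordinary class exists. This covers all quasi-split groups with all cocharacters. It also yields two-parameter families for groups which are not quasi-split.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field, with no restriction on its characteristic or residue characteristic. We write $L$ for the completion of its maximal unramified extension, $\OO$ for the valuation ring of $L$, $k$ for its residue field and $\sigma$ for the Frobenius.

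Let $G$ be a connected reductive group over $F$, $\mu$ a conjugacy class of cocharacters and $\K\subset G(L)$ a $\sigma$-stable parahoric subgroup of type $K$. Local $\K$-shtukas bounded by $\mu$ are given by the points of the closed subscheme $\Y=\K\Adm(\mu)\K$ of the perfect loop group. The $\sigma$-conjugacy classes meeting $\Y$ form the finite poset $B(G,\mu)$. Its smallest element is basic, and it has a largest element $\bmax$ (\cite{He16a}, \cite{HN18}). For $\bb=[b]$ let $\nu(\bb)$ be the Newton point, $\defect(\bb)=\rk_FG-\rk_FJ_b$ the defect and
\[
X(\mu,\bb)_K=\{g\in G(L)/\K\mid g^{-1}b\sigma(g)\in\Y\}.
\]
The maximal length of a chain from $\bb$ to $\bb'$ is denoted by $\ell[\bb,\bb']$, and the half-sum of the positive roots by $\rho$.

\subsection{Results on deformation spaces}
For a deep enough congruence subgroup $\K_N$, the Newton stratification descends to $Y=\Y/\K_N$, which is perfectly of finite type. For $y\in Y(k)$ let $\Def(y)$ be the spectrum of the completed local ring at $y$ of a finite type model of $Y$. This is our deformation space. We subtract $\dim\K/\K_N$ from all dimensions, so that $Y$ and $\Def(y)$ are of pure dimension $\pa{2\rho,\mu}$. Newton strata are denoted by $Y^\bb$, $Y^{\le\bb}$ and so on.

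Hamacher \cite[Thm.~1.1]{Ham17} proved assertion (b) below for deformation spaces of Barsotti--Tate groups with crystalline Tate tensors. There $G$ is unramified over $\mathbb Q_p$ with $p>2$, $\mu$ is of Hodge type and $\K$ is hyperspecial. Our aim is to find the range in which his theorem holds.

\begin{theorem}\label{thm criterion}
For any $(G,\mu,K)$ the following are equivalent.
\begin{enumerate}[(a)]
\item For all $\bb_0\le\bb$ in $B(G,\mu)$ and all $y\in Y^{\bb_0}(k)$, the stratum $\Def(y)^\bb$ is non-empty.
\item All these strata are non-empty of pure codimension $\ell[\bb,\bmax]$, and $\overline{\Def(y)^\bb}=\bigcup_{\bb'\le\bb}\Def(y)^{\bb'}$.
\item $\dim X(\mu,\bb)_K=\pa{2\rho,\mu-\nu(\bb)}-\ell[\bb,\bmax]$ for all $\bb\in B(G,\mu)$.
\item The inequality $\le$ in (c) holds for the basic class.
\end{enumerate}
\end{theorem}

We call such a triple \emph{good}. We call $\mu$ \emph{ordinary} if $\nu(\bmax)$ is the Galois average of $\mu$. If $G$ is quasi-split, every $\mu$ is ordinary. For ordinary $\mu$, the dimension in (b) is $\pa{\rho,\mu+\nu(\bb)}-\frac12\defect(\bb)$, as in Hamacher's theorem, and (c) is Rapoport's formula $\pa{\rho,\mu-\nu(\bb)}-\frac12\defect(\bb)$.

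A triple is good if and only if the induced triples for the $F$-simple factors of $G_{\rm ad}$ are good. So let $G$ be adjoint and $F$-simple. Then $\sigma$ permutes the $f$ components of the affine Coxeter diagram cyclically. The \emph{type} of $G$ is one component together with the automorphism $\sigma^f$, and $T$ is the set of nodes of this component which are not in $K$. We use Bourbaki's numbering and the usual names for quasi-split types. The type $B_n'$ is the diagram $\tilde B_n$ with the nodes $0$ and $1$ interchanged; it belongs to the non-split form of $\mathrm{SO}_{2n+1}$. We regard $\mu=(\mu_1,\dots,\mu_f)$ as a dominant coweight of the \'echelonnage root system, and denote the fundamental coweights by $\omega_i$. Recall that $K$ is \emph{very special} if $T$ is a single special node.

\begin{theorem}\label{thm main}
Let $G$ be adjoint and $F$-simple, and let $\mu\ne0$ be ordinary. Then $(G,\mu,K)$ is good if and only if $K$ is very special or the triple occurs, up to an isomorphism of diagrams, in the following table.
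\begin{center}
\begin{tabular}{llll}
&type&non-zero entries of $\mu$&$T$\\ \hline
(1)&$A_{n-1}$&$m\omega_1$&arbitrary\\
(2)&$A_{n-1}$&$\omega_i$&$\{0,1\}$\\
(3)&$C_n$, $D_n$, ${}^2D_n$&$\omega_n$&$\{0,1\}$\\
(4)&$C_n$&$\omega_n$&$\{1\}$\\
(5)&$B_n$, $C_n$, $D_n$, ${}^2A_{2n-1}$&$\omega_1$&$\{0,n\}$\\
(6)&$B_n$&$m\omega_1$&$\{n\}$\\
(7)&$B_n'$&$m\omega_1+m'\omega_2$ \ or \ $(m\omega_1,m'\omega_1)$&$\{n\}$
\end{tabular}
\end{center}
Here $m,m'\ge0$ and $n\ge2$, with $n\ge4$ in the types $D_n$ and ${}^2D_n$.
\end{theorem}

If $\mu$ is not ordinary, Theorem~\ref{thm criterion} still applies, but we do not obtain a list. Further good triples exist in that case, for instance Drinfeld's, where $B(G,\mu)$ has one element.

The very special case is known. Besides \cite{Ham17}, see Viehmann \cite{Vie13} for split groups in equal characteristic, Hamacher \cite{Ham20} for quasi-split groups, and Takaya \cite{Tak} for equidimensionality in mixed characteristic. Stamm \cite{Sta} found that the conjecture fails for Hilbert modular surfaces at Iwahori level, and He and Nie \cite{HN17} gave criteria for the density of the $\mu$-ordinary locus. The work closest to ours is that of G\"ortz, He and Nie \cite{GHN} on basic loci of Coxeter type. It gives the dimension of the basic locus in line (5), for $\mu=\omega_1$ in lines (1), (6) and (7), and in a few cases of small rank; we use it as an input. The dimension formula in line (1) with $m=2$ was obtained by Schremmer and Viehmann \cite{SV}.

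\subsection{Application to Shimura varieties}
For special fibres $S$ of Shimura varieties of Hodge type and for their deformation spaces, the almost product structure (\cite{Ham17}, \cite{Kim}) leads to the estimate
\begin{equation}\label{eq product}
\dim S^\bb\le\dim X(\mu,\bb)_K+\pa{2\rho,\nu(\bb)}.
\end{equation}
We take it as a hypothesis, so that the statement does not depend on a construction of integral models.

\begin{corollary}\label{cor global}
Let $S$ be a $k$-scheme of finite type or the spectrum of a complete Noetherian local $k$-algebra, of pure dimension $\pa{2\rho,\mu}$. Assume that its perfection carries a $G$-isocrystal with classes in $B(G,\mu)$, and that \eqref{eq product} holds for the classes of all closed points.
\begin{enumerate}[(1)]
\item If $(G,\mu,K)$ is good, then for all $\bb\in B(G,\mu)$ the stratum $S^\bb$ is dense in $S^{\le\bb}$, and is empty or of pure codimension $\ell[\bb,\bmax]$.
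\item The converse holds if \eqref{eq product} is an equality for the basic class.
\end{enumerate}
\end{corollary}

Cocharacters which are not minuscule in our sense arise from ramified primes. For instance, take the Hilbert--Siegel datum for $\mathrm{Res}_{E/\mathbb Q_p}\mathrm{GSp}_{2g}$ with $T=\{1\}$. For $g=2$ it is good exactly when $E/\mathbb Q_p$ is totally ramified, and for $g\ge3$ exactly when $E=\mathbb Q_p$.

\subsection{Overview}
Section~\ref{sec prelim} collects the results we use and compares different groups and levels. In section~\ref{sec upper} we bound the dimension of the basic locus for the triples in the table. In section~\ref{sec lower} we construct a Newton stratum of too large dimension in all other cases. The results above are deduced in section~\ref{sec final}.

\section{Preliminaries}\label{sec prelim}

\subsection{Notation}
Let $\I\subset\K$ be a $\sigma$-stable Iwahori subgroup, $\af$ its alcove and $\ff\subset\bar\af$ the facet of $\K$. We take the vertex $0$ as origin and let $\af$ be dominant. Let $W$ and $\tW$ be the finite Weyl group and the Iwahori--Weyl group, and let $t^\lambda\in\tW$ act as translation by $\lambda$. The simple affine reflections are $s_i$, and the linear parts of the simple affine roots are $\alpha_i$. Thus $\alpha_0=-\theta$, where $\theta$ is the highest root. The set $\Adm(\mu)$ consists of the $w$ with $w\le t^\lambda$ for some $\lambda\in W\mu$. Its element $\tau$ of length zero represents the basic class.

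Let ${}^K\tW$ be the set of shortest representatives of $W_K\backslash\tW$, and put ${}^K\!\Adm(\mu)={}^K\tW\cap\Adm(\mu)$. We have $t^\lambda\in{}^K\tW$ if and only if $\lambda$ is \emph{$K$-dominant}, that is, $\alpha_i(\lambda)\ge0$ for $i\in K$. Finally, $X_w(\bb)\subset G(L)/\I$ denotes the affine Deligne--Lusztig variety of $w\in\tW$.

\subsection{The Newton stratification}
We use the following facts.
\begin{enumerate}[(F1)]
\item $\dim X(\mu,\bb)_K=\max\{\dim X_w(\bb)\mid w\in{}^K\!\Adm(\mu)\}$, and $\Adm(\mu)\Adm(\mu')=\Adm(\mu+\mu')$ (\cite[\S3]{GH}, \cite[\S\S5--6]{He16a}).
\item The set $\I w\I\cap\bb$ is stable under a congruence subgroup. Its dimension relative to $\I$ is $\dim X_w(\bb)+\pa{2\rho,\nu(\bb)}$ (\cite[Thm.~A.1]{He16a}, \cite[Thm.~2.23]{He16b}).
\item If $s$ is simple and $\ell(sw\sigma(s))=\ell(w)-2$, then
\[\dim X_w(\bb)=1+\max\{\dim X_{sw}(\bb),\dim X_{sw\sigma(s)}(\bb)\}.\]
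Every class contains a double coset $\I x\I$ which is a single $\I$-$\sigma$-conjugacy class (\cite[\S\S3--4]{He14}).
\item (Purity.) Consider a $G$-isocrystal on the perfection of a scheme $S$ as in Corollary~\ref{cor global}, of any dimension. Let $Z\subset S^{\le\bb}$ be closed and irreducible, and let $\bb'\le\bb$. Then every irreducible component of $Z\cap S^{\le\bb'}$ has codimension at most $\ell[\bb',\bb]$ in $Z$. This is topological strong purity (\cite[\S2.1]{Ham17}, \cite{Vie21}, \cite{SV}), applied along a chain.
\end{enumerate}
Purity applies to $Y$, because $\Y\to Y$ has sections over affine open subsets. We define the \emph{excess} of $\bb\in B(G,\mu)$ by
\begin{equation}\label{eq excess}
\begin{split}
\exc(\bb)&=\dim X(\mu,\bb)_K-\pa{2\rho,\mu-\nu(\bb)}+\ell[\bb,\bmax]\\
&=\ell[\bb,\bmax]-\codim Y^\bb.
\end{split}
\end{equation}
The second equality is (F2). By (F4) we have $\exc(\bb)\ge0$. The excess is additive in products.

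\subsection{Change of group and level}
The poset $B(G,\mu)$, the defects and the numbers $\dim X_w(\bb)$ depend only on the affine Weyl group, $\sigma$ and $\mu$ (\cite[\S3, Thm.~6.1]{He14}). Until the end of section~\ref{sec lower} we may therefore assume that $F=\mathbb F_q(\!(t)\!)$ with $q$ odd, and that $G$ is adjoint and split over $L$. We also assume that $\mu$ is ordinary.

The last condition means that $\alpha_i(\mu)=0$ for all non-distinguished nodes $i$ of the Tits index. Indeed, in that case a conjugate $\lambda$ of $\mu$ is central in a minimal Levi subgroup, and $\bmax=[t^\lambda]$ has defect $0$. Conversely, suppose that the average of $\mu$ is a Newton point in $B(G,\mu)$. By Kottwitz's classification, the inner twist defining $G$ then comes from the centraliser of this average in the quasi-split form.

For a Galois orbit $o$ of simple roots, let $\varpi_o$ be the sum of the corresponding fundamental weights. Put
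\[
\len(v)=\sum_o\bigl(\lceil\pa{\varpi_o,v+\sigma(0)}\rceil-\lceil\pa{\varpi_o,\sigma(0)}\rceil\bigr).
\]
Chai's length formula (\cite[Thm.~7.4]{Cha}, \cite[Thm.~3.4]{Vie20}, \cite[Prop.~3.8]{Ham15}), applied to the quasi-split inner form, gives
\begin{equation}\label{eq length}
\ell[\bb,\bmax]=\len(\mu-\nu(\bb))=\pa{\rho,\mu-\nu(\bb)}+\tfrac12\defect(\bb).
\end{equation}
If $\mu$ does not vanish on $o$, then $o$ is a break point of $\nu(\bmax)$, so that $\pa{\varpi_o,\sigma(0)}\in\ZZ$. The expected dimension of $X(\mu,\tau)_K$ is the integer
\[
d(\mu)=\pa{2\rho,\mu}-\len(\mu)=\pa{\rho,\mu}-\tfrac12\defect(\tau).
\]
Here $\defect(\tau)$ is the dimension of the fixed space of $\sigma$ in the apartment minus that of $\tau\sigma$.

\begin{lemma}\label{lem compare}
\begin{enumerate}[(1)]
\item Enlarging $K$ does not increase the excess.
\item Let $P=MN$ be a semistandard parabolic $F$-subgroup, and choose $\mu$ dominant for a Borel subgroup of $P_L$. The excess of a class for $(M,\mu,\K\cap M(L))$ is at most that of its image in $B(G,\mu)$.
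\item Let $G$ be an unramified Weil restriction of $G'$. Under the identification $B(G,\mu)=B(G',\sum\mu_j)$, the excess for $G'$ is at most that for $G$. They agree if only one $\mu_j$ is non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (F1).

For (2), note that $\Y$ is the closure of $\bigcup_{\lambda\in W\mu}\K t^\lambda\K$, and likewise for $M$. So the variety for $M$ embeds into the one for $G$. A Newton point $\nu$ in $B(M,\mu)$ is the average of $\mu$ minus a non-negative combination of simple coroots of $M$. Hence it is $G$-dominant, and $\pa{\rho_M,\mu-\nu}=\pa{\rho,\mu-\nu}$. The defects agree, because the $\sigma$-centraliser in $M$ is a Levi subgroup of the one in $G$. Now use \eqref{eq length}.

In (3), the variety for $G$ consists of the tuples $(g_1,\dots,g_f)$ with $g_j^{-1}g_{j+1}\in\Y(\mu_j)$, where $g_{f+1}=b\sigma^f(g_1)$. By (F1), the first coordinate maps it onto the variety for $G'$. This map is bijective if only one $\mu_j$ is non-zero. The expected dimensions agree.
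\end{proof}

\subsection{Basic loci of Coxeter type}
\begin{proposition}[G\"ortz--He--Nie]\label{prop GHN}
Consider the following data with $f=1$.
\begin{enumerate}[(i)]
\item Types $B_r$, $C_r$, ${}^2A_{2r-1}$ ($r\ge2$) and $D_r$ ($r\ge3$), with $\mu=\omega_1$ and $T_0=\{0,r\}$.
\item Types ${}^2A_{2r}$ ($r\ge1$) and ${}^2D_r$ ($r\ge3$) with $\mu=\omega_1$, and type $A_r$ ($r\ge2$) with $\mu=\omega_1+\omega_r$. Here $T_0=\{0\}$.
\item Type $B_r'$ ($r\ge2$), with $\mu=\omega_1$ and $T_0=\{r\}$.
\end{enumerate}
If $T\subset T_0$ up to isomorphism, then $\dim X(\mu,\tau)_K=d(\mu)$. Otherwise there is a $w\in{}^K\!\Adm(\mu)$ with $\ell(w)>d(\mu)$ such that $w\sigma$ fixes a point of $\bar\af$.
\end{proposition}

\begin{proof}
In each case $d(\mu)=\rk_FJ_\tau$. By \cite[Thms.~1.2--1.4]{GHN}, the dimension is at least this rank, with equality exactly for the stated $T$. These pairs are fully Hodge--Newton decomposable. Hence every $w\in{}^K\!\Adm(\mu)$ with $X_w(\tau)\ne\emptyset$ has a $\sigma$-support generating a finite group, and $\dim X_w(\tau)=\ell(w)$ (\cite[\S2]{GHN}).
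\end{proof}

\section{Upper bounds for the basic locus}\label{sec upper}

\subsection{Iwahori orbits}
We use a standard application of Lang's theorem; compare \cite[\S11]{GHKR}. For $z\in\tW$ let $w=z^{-1}\tau\sigma(z)$ and $\I'=z^{-1}\I z$. Then
\begin{equation}\label{eq cell}
\dim\bigl(X(\mu,\tau)_K\cap\I z\K/\K\bigr)=\dim\,(\Y\cap\I'w\K)/\K .
\end{equation}
Indeed, $\delta=\mathrm{Int}(w)\circ\sigma$ is a Frobenius of $\I'$, and $(zi)^{-1}\tau\sigma(zi)=i^{-1}\delta(i)w$ for $i\in\I'$. The map $i\mapsto i^{-1}\delta(i)$ is finite and surjective modulo deep congruence subgroups. The stabilisers of $\K$ and $w\K$ in $\I'$ have the same codimension, since $\delta$ maps the first onto the second.

\subsection{Multiples of $\omega_1$ in type $A$}
The following count is similar to that of Lusztig and Smelt \cite{LS} for affine Springer fibres.

\begin{proposition}\label{prop A}
In line (1) of the table we have $\dim X(\mu,\tau)_K\le d(\mu)$.
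\end{proposition}

\begin{proof}
We may take $G=\mathrm{GL}_n$ and $\K=\I$. Index a basis by $v_j$, $j\in\ZZ$, with $v_{j+n}=tv_j$. Let $\I$ stabilise the lattices $\pa{v_j\mid j\ge r}$ and let $\tau v_j=v_{j+m}$. Elements of $\Y$ map each of these lattices into itself.

The coset $z\I$ corresponds to a chain $\Lambda_r=\pa{v_j\mid\varphi(j)\ge r}$, where $\varphi$ is a bijection of $\ZZ$ with $\varphi(j+n)=\varphi(j)+n$. By \eqref{eq cell}, we must bound the dimension of the set of chains $i\tau\Lambda_\bullet$ with $i\in\I$ and $i\tau\Lambda_r\subset\Lambda_r$ for all $r$. Write $iv_{j+m}=\sum_{l\ge j}c_{jl}v_{l+m}$ with $c_{jl}\in k$. The condition says that $c_{jl}=0$ unless $\varphi(l+m)\ge\varphi(j)$. The stabiliser of $\tau\Lambda_\bullet$ is given by $c_{jl}=0$ unless $\varphi(l)\ge\varphi(j)$. As $c_{jj}\ne0$, we may assume that $\varphi(j+m)>\varphi(j)$ for all $j$.

Consider the pairs $(j,l)$ with $\varphi(l)<\varphi(j)<\varphi(l+m)$, up to simultaneous translation by $n$. There are $n(m-1)$ of them. Let $A$, $C$ and $A'$ be the numbers of those with $j<l$, $l<j<l+m$ and $j>l+m$. The dimension in question is $A$. Both $A$ and $A'$ equal the number of inversions of $\varphi$ minus the number of inversions at distance greater than $m$. Thus $2A=n(m-1)-C$.

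The set $B_r=\{l\mid\varphi(l-m)<r\le\varphi(l)\}$ contains one element of each class modulo $m$, and so defines a total order on $\ZZ/m$. We obtain $B_{r+1}$ from $B_r$ by replacing $j=\varphi^{-1}(r)$ by $j+m$. This changes the order by one transposition for each pair $(j,l)$ counted by $C$. Since $B_{r+n}=B_r+n$, addition of $n$ on $\ZZ/m$ is a product of $C$ transpositions. Hence $C\ge m-\gcd(m,n)$, and
\[2A\le m(n-1)-(n-\gcd(m,n))=2d(\mu).\qedhere\]
\end{proof}

\subsection{Minuscule cocharacters}
\begin{proposition}\label{prop min}
In lines (2), (3) and (4) we have $\dim X(\mu,\tau)_K\le d(\mu)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem compare}(1) we may assume $T=\{0,1\}$. Put $\xi=e_1$. Then $\ff$ is the edge from $0$ to $\xi$, or to $\xi/2$ in type $C$. Fix $z$ and $w$ as in \eqref{eq cell}. Let $p\in z^{-1}\af$ be a fixed point of $w\sigma$, and let $\delta$ now denote the linear part of $w\sigma$.

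\emph{Step 1: a bound by walls.} The cell $\I'w\K/\K$ is an affine space with one coordinate for each wall strictly separating $p$ from $w\ff$. The maximal torus, extended by loop rotation, acts on it with pairwise non-proportional weights and contracts it to $w$. The dimension of a closed stable subset is at most the number of coordinate axes it contains, because its projection to their span has a finite zero fibre. (This is the argument of Carrell and Peterson \cite{Car}.) So we may assume $w\in\Y$, and \eqref{eq cell} is at most the number of separating walls whose reflection $s$ satisfies $sw\in\Y$.

An element of $\tW$ lying in $\Y$ moves both ends of $\ff$ by vectors in the convex hull of $W\mu$ (\cite{KR}). Suppose that it maps $0$ to $\lambda'$, and that its linear part maps $\xi$ to $\xi'$. Then $\lambda'\in W\mu$ and
\begin{equation}\label{eq perm}
\xi'=\xi\quad\text{or}\quad(\lambda',\xi)>0>(\lambda',\xi'),\qquad\text{and $\xi'\ne-\xi$ in type $D$.}
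\end{equation}
Let $\lambda=w(0)=p-\delta p$. Since $(\lambda,\xi)\ne0$, we have $\delta\xi\ne\xi$. We now choose coordinates.
\begin{itemize}
\item In type $A$, write $\lambda\in\{0,1\}^n$ and $\delta e_c=e_{\bar c}$. Then $p_{\bar c}=p_c+\lambda_{\bar c}-i/n$. We have $\xi=e_a$ with $\lambda_a=1$ and $\lambda_{\bar a}=0$. Put $\beta=e_a-e_{\bar a}$.
\item In types $C$ and $D$, change signs so that $\lambda=(\frac12,\dots,\frac12)$, and write $\delta e_c=\epsilon_ce_{\bar c}$. Then $p_{\bar c}=\frac12+\epsilon_cp_c$. Since $w\sigma$ is conjugate to $\tau\sigma$, the map $c\mapsto\bar c$ is an involution with at most one fixed point. Each of its orbits must contain a sign $-1$, so $p_c+p_{\bar c}=\frac12$ for all $c$. We have $\xi=e_a$ with $\epsilon_a=-1$, and $\bar a\ne a$ in type $D$. Put $\beta=e_a+e_{\bar a}$.
\end{itemize}
In all cases $0<\beta(p)<1$.

Among the $\pa{2\rho,\mu}$ roots with $\alpha(\lambda)=1$, let $A$, $C$ and $A'$ count those with $\alpha(p)<0$, $0<\alpha(p)<1$ and $\alpha(p)>1$. Equally many walls separate $p$ from $0$ and from $\lambda=w\sigma(0)$. Hence $A=A'$ and $2A=\pa{2\rho,\mu}-C$.

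A wall with $sw\in\Y$ passes through $0$ or $\lambda$, because $s(\lambda)\in W\mu$. If it misses $0$ and does not contain $w\ff$, then by \eqref{eq perm} it is the wall $\beta=1$, which is not separating. Among the $A$ walls $\alpha=0$ above, \eqref{eq perm} excludes those with $\alpha(\xi)\ne0$. The remaining candidates are the walls $\alpha=0$ with $\alpha(\lambda)=0$, $\alpha(\delta\xi)>0$ and $\alpha(p)<0$. In type $D$, \eqref{eq perm} excludes $\alpha=e_a-e_{\bar a}$. Altogether, \eqref{eq cell} is at most $A+E$, where
\[
E=\begin{cases}\#\{c\mid\lambda_c=0,\ p_{\bar a}<p_c<p_a\}&\text{in type }A,\\
\#\{c\mid -p_a<p_c<p_{\bar a}\}&\text{in type }C,\\
\#\{c\ne a\mid -p_a<p_c<p_{\bar a}\}&\text{in type }D.\end{cases}
\]
As $A$ and $d(\mu)$ are integers, it remains to prove $C\ge\defect(\tau)+2E-1$.

\emph{Step 2: type $A$.} The permutation $c\mapsto\bar c$ has $g=\gcd(i,n)$ cycles, and $\defect(\tau)=n-g$. Each cycle gives a closed walk on $\mathbb R$ with steps from $p_c$ to $p_{\bar c}$. Form a graph on the $n$ steps, joining an ascent and a descent when their open intervals overlap. The ascent ending at $p_j$ overlaps the descent ending at $p_c$ if and only if $0<p_j-p_c<1$. So the graph has $C$ edges.

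A general point of $\mathbb R$ lies in equally many ascents and descents, and these span a complete bipartite subgraph. The $p_c$ are distinct, so the open intervals of one closed walk have connected union. Thus the graph has at most $g$ components. A point just below $p_a$ lies in $E+1$ descents, which gives a subgraph with first Betti number $E^2$. Therefore $C\ge n-g+E^2\ge\defect(\tau)+2E-1$.

\emph{Step 3: types $C$ and $D$.} The roots $e_c+e_{\bar c}$ take the value $\frac12$ at $p$. For each $c$ counted by $E$, the roots $e_a+e_c$ and $e_{\bar a}+e_{\bar c}$ take values in $(0,\frac12)$ and $(\frac12,1)$. In type $C$ this gives $C\ge\lceil n/2\rceil+2E=\defect(\tau)+2E$. In type $D$ it gives $C\ge\lfloor n/2\rfloor+2E$.

In type $D$, let $\eta$ be the number of $c$ with $\epsilon_c=1$. Such a $c$ has $p_c=0$, so $\eta\le1$. The fixed space of $\delta$ has dimension $\lfloor n/2\rfloor-\eta$. The number $n-\eta$ of sign changes is even for $D_n$ and odd for ${}^2D_n$. It follows that $\defect(\tau)=\lfloor n/2\rfloor$, except for split $D_n$ with $n$ odd, where $\eta=1$ and $\defect(\tau)=\lfloor n/2\rfloor+2$. In that case take $j$ and $l$ with $\epsilon_j=1$ and $\bar l=l$. Both differ from $a$, and $e_j+e_l$ takes the value $\frac14$ at $p$. This is the one further root we need.
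\end{proof}

\subsection{Odd orthogonal groups}
\begin{proposition}\label{prop B}
In lines (6) and (7) we have $\dim X(\mu,\tau)_K\le d(\mu)$.
\end{proposition}

\begin{proof}
Put $\epsilon=0$ in line (6) and $\epsilon=1$ in line (7). Let $V_n'$ be the quadratic space over $L$ with hyperbolic basis $v_0,v_0',\dots,v_n,v_n'$, and let $\Lambda_n$ be the lattice spanned by this basis. Let $\sigma$ fix the basis vectors, except that it interchanges $v_1$ and $v_1'$ if $\epsilon=1$. Put $V_n=(v_0-tv_0')^\perp$. Then $G_n=\mathrm{SO}(V_n)$ has type $B_n$ or $B_n'$, and the stabiliser of $\Lambda_n$ in $G_n(L)$ is $\K$. For $n=1$ it is an Iwahori subgroup.

For two lattices let $h(\Lambda,\Lambda')$ be the length of $\Lambda/(\Lambda\cap\Lambda')$. We have $h(\Lambda_n,g\Lambda_n)\le m$ for $g\in\Y(m\omega_1)$, since this condition is closed and holds for the translations. Represent the basic class by an element $b\in G_1(L)$ of length zero, and put $\Phi=b\sigma$. Let $f=1+\epsilon$, and let $Z_n(m_1,\dots,m_f)$ be the space of tuples $(\Lambda^1,\dots,\Lambda^f)$ in $G_n(L)\Lambda_n$ with $h(\Lambda^j,\Lambda^{j+1})\le m_j$, where $\Lambda^{f+1}=\Phi\Lambda^1$. We claim that for all $m_j\ge0$
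\begin{equation}\label{eq claim}
\dim Z_n(m_1,\dots,m_f)\le(n-\tfrac12)\textstyle\sum m_j+\frac\epsilon2 .
\end{equation}

\emph{The case $n=1$.} One computes that $h(\Lambda_1,w\Lambda_1)$ is $\ell(w)$ for a translation $w$ and $\ell(w)+1$ for a reflection. If $X_w(b)\ne\emptyset$, then either $w\sigma$ acts trivially on the apartment and the dimension is $0$, or $w\sigma$ is a reflection and the dimension is at most $\frac12(\ell(w)+1)$ by (F3). This proves the claim for $\epsilon=0$.

For $\epsilon=1$, let $w_j$ be the relative position of $\Lambda^j$ and $\Lambda^{j+1}$, and let $w$ be that of $\Lambda^1$ and $\Phi\Lambda^1$. In the tree, the choices for $\Lambda^2$ have dimension $\frac12(\ell(w_1)+\ell(w_2)-\ell(w))$ if $w=w_1w_2$. Otherwise they have dimension $\frac12(\ell(w_1)+\ell(w_2)-\ell(w)+1)$, and $w$ and $w_1w_2$ have opposite orientations. The claim follows at once if $w=w_1w_2$ or if some $w_j$ is a reflection. In the remaining case $w$ is a reflection. Then $w\sigma$ preserves the orientation, so $\dim X_w(b)\le0$, and the claim follows again.

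\emph{The induction step.} For $n\ge2$, the group $W_K=W(D_n)$ is transitive on the vectors $\pm e_i$. The Iwasawa decomposition therefore gives
\[
\Lambda^j=U(y_j)\bigl(t^{c_j}\OO v_n\oplus\Gamma^j\oplus t^{-c_j}\OO v_n'\bigr)
\]
with $c_j\in\ZZ$, $\Gamma^j\in G_{n-1}(L)\Lambda_{n-1}$ and $y_j\in V_{n-1}/t^{c_j}(V_{n-1}\cap\Gamma^j)$. Here $U(y)$ fixes $v_n$, maps $x\in V'_{n-1}$ to $x-(x,y)v_n$, and maps $v_n'$ to $v_n'+y-\frac12(y,y)v_n$. We have $c_{f+1}=c_1$, $\Gamma^{f+1}=\Phi\Gamma^1$ and $y_{f+1}=\Phi y_1$.

Put $h_j=h(\Gamma^j,\Gamma^{j+1})$. Let $l\le\min(c_j,c_{j+1})$ be maximal with $y_{j+1}-y_j\in t^l(\Gamma^j+\Gamma^{j+1})$. Filter by $Lv_n\subset v_n^\perp\subset V_n'$. The graded pieces of $\Lambda^j\cap\Lambda^{j+1}$ have colengths at least
\[
\max(c_j,c_{j+1})-c_j,\qquad h_j+\min(c_j,c_{j+1})-l,\qquad c_j-l
\]
in those of $\Lambda^j$. For the middle piece we use that $\Gamma^j\cap\Gamma^{j+1}$ is dual to $\Gamma^j+\Gamma^{j+1}$. The sum is at most $m_j$. Hence $l\ge l_j:=\lceil\frac12(c_j+c_{j+1}+h_j-m_j)\rceil$, and
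\[
y_{j+1}-y_j\in t^{l_j}\bigl(V_{n-1}\cap(\Gamma^j+\Gamma^{j+1})\bigr).
\]
Since $\Phi$ has slope zero, $(y_j)\mapsto(y_{j+1}-y_j)$ is a Lang map modulo any $\Phi$-stable lattice, and it preserves dimensions. For fixed $c_j$ and $\Gamma^j$, the possible $y_j$ thus form a set of dimension at most
\[
\sum_j\bigl((2n-1)(c_j-l_j)+h_j\bigr)\le\sum_j\bigl((n-\tfrac12)(m_j-h_j)+h_j\bigr).
\]
Adding $\dim Z_{n-1}(h_1,\dots,h_f)\le(n-\frac32)\sum h_j+\frac\epsilon2$ proves \eqref{eq claim}.

If the non-zero entries of $\mu$ are the $m_j\omega_1$, then $d(\mu)$ is the integral part of the right hand side of \eqref{eq claim}, and we are done.

It remains to treat $\epsilon=1$ and $\mu=m_1e_1+m_2e_2$ with $m_1\ge m_2>0$. Here $n\ge3$, as $\mu$ is ordinary, so $\Y(\mu)=\overline{\K t^\mu\K}$. The convolution map on $\Y(m_1\omega_1)\times^\K\Y(m_2\omega_1)/\K$ is proper and $\K$-equivariant. Its fibre over $t^\mu$ contains the corresponding fibre for the Levi factor $\mathrm{GL}_2$ at hyperspecial level, which has dimension $m_2$. So all fibres over $\Y(\mu)$ have dimension at least $m_2$. Therefore $\dim X(\mu,\tau)_K\le\dim Z_n(m_1,m_2)-m_2\le d(\mu)$.
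\end{proof}

\section{Strata of excess dimension}\label{sec lower}

\subsection{A criterion}
We call $(G,\mu,K)$ \emph{obstructed} if, for every ordinary dominant $\mu'$, some class has positive excess for $(G,\mu+\mu',K)$. By Lemma~\ref{lem compare}, a triple is obstructed if it becomes so after enlarging $K$, or after passing to a simple factor of a Levi subgroup.

\begin{lemma}\label{lem criterion}
Let $w=uw'\sigma(u)^{-1}\in{}^K\!\Adm(\mu)$ with $u$ in the affine Weyl group and $\ell(w)=2\ell(u)+\ell(w')$. Let $p\in\bar\af$, and let $\eta$ be the dominant conjugate of $w'\sigma(p)-p$. If
\[
\ell(u)+\ell(w')+\len(\mu-\eta)>\pa{2\rho,\mu},
\]
then $(G,\mu,K)$ is obstructed. If $w'\sigma$ fixes $p$, the condition reads $\ell(u)+\ell(w')>d(\mu)$.
\end{lemma}

\begin{proof}
Let $\bb$ be the generic class of $\I w'\I$. For $g\in\I w'\I$, the vector distance from $p$ to $g\sigma(p)$ in the building is $\eta$. The triangle inequality, applied to the powers of $g\sigma$, gives Mazur's inequality $\pa{\varpi_o,\nu(\bb)}\le\pa{\varpi_o,\eta}$. By (F1), (F2) and (F3) we have $\dim X(\mu,\bb)_K\ge\ell(u)+\ell(w')-\pa{2\rho,\nu(\bb)}$. Now \eqref{eq excess} and \eqref{eq length} show that $\exc(\bb)>0$.

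It remains to see that the hypothesis passes to $\mu+\mu'$. Choose general points $q'\in w\af$ and $q\in\af$, with $q$ close to $\ff$. As $w\in{}^K\tW$, the Weyl chamber of $q'-q$ consists of $K$-dominant vectors. Let $\lambda'\in W\mu'$ lie in its closure, and put $w_1=t^{\lambda'}w$. Every root is monotone along $q,q',q'+\lambda'$. Hence $w_1\in{}^K\tW$ and $\ell(w_1)=\ell(w)+\pa{2\rho,\mu'}$. By (F1), $w_1\in\Adm(\mu+\mu')$.

We have $w_1=uw_1'\sigma(u)^{-1}$, where $w_1'=t^{\lambda''}w'$ with $\lambda''\in W\mu'$. The value of $\ell(w_1)$ forces $\ell(w_1')=\ell(w')+\pa{2\rho,\mu'}$. Finally, the dominant conjugate of $w_1'\sigma(p)-p$ is at most $\mu'+\eta$.
\end{proof}

We take $u=1$ unless stated otherwise. The first special case below is close to the criterion in \cite{GHN}, and the second to the density criterion in \cite{HN17}.

\begin{lemma}\label{lem special}
Let $\lambda\in W\mu$ be $K$-dominant. The triple is obstructed in each of the following cases.
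\begin{enumerate}[(1)]
\item $\tau\sigma$ fixes a special vertex $j$, and $N>d(\mu)$. Here $N$ is the number of roots which are positive for the basis $\{\alpha_i\}_{i\ne j}$ and negative on $\lambda$.
\item $W\mu$ is stable under the linear part $\bar\sigma$ of $\sigma$, and $\bar\sigma\lambda\ne\lambda$.
\end{enumerate}
In particular, in a simply laced type, $\theta^\vee$ is obstructed unless $\sigma$ preserves every node of $T$ and every connected component of $K$.
\end{lemma}

\begin{proof}
(1) The longest initial segment $v$ of $t^\lambda$ which fixes the vertex $j$ has length $N$. Take $w=v\tau$.

(2) Take $w=t^\lambda$ and $p=x+\varepsilon\lambda$, with $x\in\af$ fixed by $\sigma$ and $\varepsilon>0$ small. Then $\eta$ is conjugate to $(1-\varepsilon)\lambda+\varepsilon\bar\sigma\lambda$. So $\eta\le\mu$, and $\eta$ is shorter than $\mu$. Hence $\pa{\varpi_o,\mu-\eta}>0$ for an orbit $o$ on which $\mu$ does not vanish, and $\len(\mu-\eta)\ge1$.

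For the last assertion, apply (2) to $-\alpha_l^\vee$ for $l\in T$, and to the highest coroots of the components of $K$.
\end{proof}

\subsection{Examples}
We write triples as (type, $\mu$, $T$).

\begin{lemma}\label{lem examples}
The following triples are obstructed.
\begin{enumerate}[(1)]
\item Type $B_r$ ($\epsilon=0$) or $B_r'$ ($\epsilon=1$) with $T=\{r\}$, if the non-zero entries of $\mu$ are $\omega_{i_1},\dots,\omega_{i_s}$ with $\sum i_j=2+\epsilon$. Also type $A_1$ at Iwahori level with non-zero entries $(\omega_1,\omega_1)$.
\item $({}^2A_{2r-1},\omega_2,\{0,r\})$ for $r\ge3$, and $(F_4,\omega_1,\{4\})$. Also $({}^3D_4,\omega_1)$ and $(G_2,\omega_2)$ with $T\ne\{0\}$.
\item For any $T$: the non-split form of $C_4$ with $\omega_4$; $\mathrm{SO}_{2r}$ of Witt index $r-2\ge1$ with $\omega_1$; and $\mathrm U_{2r}$ of Witt index $r-1\ge1$ with $\omega_1$.
\item $(B_3,\omega_3,\{0,1\})$, $(C_3,\omega_3,\{1,2\})$, $(C_3,2\omega_3,\{1\})$ and $(C_4,\omega_4,\{2\})$.
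\item $(C_3,\omega_2,\{0,3\})$, and $(G_2,\omega_1)$ with $T\ne\{0\}$.
\item The types in Proposition~\ref{prop GHN}(i), with $\mu=2\omega_1$ and $T=\{0,r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The parity of $\sum i_j$ implies that $\tau\sigma$ fixes a special vertex, and $d(\mu)=\pa{\rho,\mu}+\frac\epsilon2$. By symmetry we may take this vertex to be $0$ in each component. The conjugate $-(e_{r-i+1}+\dots+e_r)$ of $\omega_i$ is $K$-dominant. It contributes $ir-\binom i2=\pa{\rho,\omega_i}+\frac i2$ to $N$, so $N=d(\mu)+1$. Type $A_1$ is the case $r=1$.

(2) and (3) follow from Lemma~\ref{lem special}(1) with the data below. For ${}^3D_4$ we let $\sigma$ act by $1\mapsto3\mapsto4\mapsto1$, and for $\mathrm U_{2r}$ by $l\mapsto1-l$ on $\ZZ/2r$. For $C_4$ and $\mathrm{SO}_{2r}$, the automorphism $\tau\sigma$ is trivial. Up to isomorphism, $T$ contains a node $l$ as indicated.
\begin{center}
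\begin{tabular}{llllll}
&$l\in T$&$\lambda$&$j$&$N$&$d(\mu)$\\ \hline
${}^2A_{2r-1}$&$0$ and $r$&$e_1+e_{r+1}$&$1$&$3r-3$&$2r-2$\\
$F_4$&$4$&$e_2-e_1$&$0$&$10$&$8$\\
${}^3D_4$&$2$; $4$&$e_3$; $-e_4$&$3$&$5$; $6$&$3$\\
$G_2$&$1$; $2$&$\omega_2-\omega_1$; $-\omega_2$&$0$&$4$; $5$&$3$\\
$C_4$&$l\ge2$&$\omega_4-e_1-\dots-e_l$&$0$&$\ge7$&$6$\\
$\mathrm{SO}_{2r}$&$1\le l\le r-2$&$-e_l$&$0$&$2r-l-1$&$r$\\
$\mathrm U_{2r}$&$l\ne1,r+1$&$e_{l+1}$&$1$ or $r+1$&$(l-j)\bmod 2r$&$r$
\end{tabular}
\end{center}
In the last line, one of the two choices of $j$ gives $N>r$.

(4) We have the following reduced expressions in $B_3$, $C_3$ and $C_4$:
\begin{gather*}
t^{(1,1,1)}=s_0s_2s_1s_3s_2s_0s_3s_2s_3\tau,\qquad
t^{\frac12(-1,1,1)}=s_1s_0s_2s_1s_3s_0\tau,\\
t^{\frac12(-1,-1,1,1)}=(s_2s_1s_3s_0s_4)^2\tau .
\end{gather*}
In the four cases $d(\mu)=4,2,6,4$. In the first three, take
\[
w=s_0s_2s_1s_2s_0\tau,\qquad w=s_1s_2s_1\tau,\qquad w=s_1s_0s_2s_1s_0s_2s_1 .
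\]
The third is the product of the elements $s_1s_0s_2s_1s_0\tau$ and $s_1s_2\tau$ of $\Adm(\omega_3)$. Each $w$ lies in ${}^K\!\Adm(\mu)$ and fixes a point of $\bar\af$. In the fourth case take $u=s_2$ and $w'=s_1s_3s_0s_4\tau$, which fixes the vertex $2$.

(5) For $C_3$, let $\lambda=(1,0,-1)$, $w=t^\lambda s_1s_2$ and $p=(\frac12,\frac12,0)$. Then $\ell(w)=\pa{2\rho,\mu}-2$, $\eta=\mu/2$ and $\len(\mu-\eta)=3$. For $G_2$, let $\lambda=-\omega_1$ if $1\in T$, and $\lambda=\omega_1-3\omega_2$ if $2\in T$. Take $w=t^\lambda s_0$ and $p=0$. Then $\ell(w)=\pa{2\rho,\mu}-1$, $\eta=\omega_2$ and $\len(\mu-\eta)=2$.

(6) Outside type $C$, write $t^{\omega_1}=v\tau_1$ with $\ell(\tau_1)=0$. Then $\tau=\tau_1^2$, and both $\tau\sigma$ and $v$ fix the vertex $1$. Thus $d(\mu)=\pa{2\rho,\omega_1}=\ell(v)$. The element $v$ is shortest in $Wv$ and involves all $s_i$ with $i\ne1$. Hence $w=s_rv\tau$ lies in ${}^K\tW$, has length $d(\mu)+1$, and $w\sigma$ fixes the vertex $1$. It is admissible by (F1), since $w=(s_r\tau_1)(\tau_1^{-1}t^{\omega_1}\tau_1)$.

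In type $C$ we have $t^{2\omega_1}=(s_0s_\theta)^2$ and $d(\mu)=2r$. For the same reasons, $w=(s_rs_0)(s_\theta s_0)$ lies in ${}^K\!\Adm(\mu)$ and has length $2r+2$. Take $u=s_0$ and $w'=s_rs_\theta$, which fixes $0$.
\end{proof}

\subsection{Fundamental coweights}
\begin{proposition}\label{prop fundamental}
Let $G$ be absolutely simple, $K$ not very special, and $\omega_i$ ordinary and not obstructed. Then $(G,\omega_i,K)$ occurs in the table.
\end{proposition}

\begin{proof}
Fix a $\sigma$-invariant point $x\in\ff$. Call a root \emph{integral} if its value at $x$ is an integer. By assumption, not all roots are integral. The level of a Levi subgroup is the facet of the same point $x$. So Proposition~\ref{prop GHN} and the lemmas above apply to every Levi factor containing the node $i$, and to all its conjugates under the relative Weyl group.

Suppose that $i$ is the first node of a Levi factor as in Proposition~\ref{prop GHN}(i). We call the conjugates of its pair of (relative) roots $e_1\pm e_2$ \emph{test pairs}. On the edge $\{0,r\}$ all coordinates are equal. Hence every test pair contains an integral root. We also use the following remark.
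\begin{itemize}
\item[$(*)$] If every orthogonal pair in a system of type $D_4$ contains an integral root, then all its roots are integral.
\end{itemize}
To see this, write the system as $\{\pm e_j\}\cup\{\frac12(\pm1,\pm1,\pm1,\pm1)\}$. If $e_1$ is not integral, then $e_2,e_3,e_4$ are, so no half-sum is. But two of the half-sums are orthogonal.

Below, $T$ is described up to isomorphism. We skip the cases which Proposition~\ref{prop GHN} covers directly, such as $B_2=C_2$ and the outer nodes of $D_4$.

\emph{Type $A_{n-1}$, $1<i<n-1$.} The factor $A_3=D_3$ makes every orthogonal pair a test pair. So all coordinates of $x$ but one are congruent modulo $\ZZ$, and $T=\{0,1\}$.

\emph{Types $D_n$ and $E_n$.} In type $E_n$, and in type $D_n$ with $2\le i\le n-2$, all orthogonal pairs are test pairs. This contradicts $(*)$. In type $D_n$ with $n\ge5$ and $i\ge n-1$, any two roots with disjoint supports form a test pair. Join the indices $a$ and $c$ if $e_a\pm e_c$ are not both integral. This graph has no two disjoint edges. It has no isolated vertex, since otherwise all roots would be integral. So it is a star, and $T=\{0,1\}$.

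\emph{Type $B_n$, $n\ge3$.} For $2\le i<n$, the pairs $e_a\pm e_c$ are test pairs, so $n\in T\subset\{0,n\}$. The factor $(B_{n-i+2},\omega_2)$ is then obstructed by Lemma~\ref{lem examples}(1). For $i=n$, the pairs $e_a,e_c$ are test pairs, so $T=\{0,1\}$. A factor $B_3$ is then obstructed by Lemma~\ref{lem examples}(4).

\emph{Type $C_n$, $n\ge3$.} For $2\le i<n$, the pairs $e_a\pm e_c$ give $T=\{0,n\}$. If $i\le n-2$, then $e_1+e_2,\ e_3+e_4$ is a test pair with no integral root. If $i=n-1$, apply Lemma~\ref{lem examples}(5). For $i=n$, the pairs $2e_a,2e_c$ give $T\subset\{l,l+1\}$ for some $l$. Lemma~\ref{lem examples}(4) excludes the nodes $2,\dots,n-2$, as well as $T=\{1,2\}$ for $n=3$. This leaves $T=\{1\}$ and $T=\{0,1\}$.

\emph{Type $F_4$.} For $i=3,4$, all orthogonal pairs of short roots are test pairs. By $(*)$ the short roots are integral, hence all roots are. For $i=1,2$, the long roots are integral for the same reason, so $T=\{4\}$. Now use Lemma~\ref{lem examples}(2) for $i=1$, and Lemma~\ref{lem examples}(1) in a factor $B_3$ for $i=2$.

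\emph{Types $G_2$ and ${}^3D_4$.} These are covered by Lemma~\ref{lem examples}(2),(5) and the last assertion of Lemma~\ref{lem special}.

\emph{Types ${}^2A$ and ${}^2D$.} If $i$ is the first node of a factor ${}^2A_{2r}$ or ${}^2D_r$, then all conjugates of the roots of this factor are integral by Proposition~\ref{prop GHN}(ii). They generate the root lattice, which is a contradiction. Two cases remain. In type ${}^2A_{2n-1}$ with $i<n$, the test pairs give $T=\{0,n\}$, and Lemma~\ref{lem examples}(2) gives $i=1$. In type ${}^2D_n$ with $i=n$, the factor ${}^2A_3$ gives the test pairs $e_a,e_c$ with $a,c<n$, so $T=\{0,1\}$.

\emph{Type ${}^2E_6$.} Every node is the first node of a factor ${}^2A_3$, ${}^2A_5$, ${}^2D_3$ or ${}^2D_4$. In each case, every orthogonal pair of short roots of the relative system $F_4$ contains an integral root. This contradicts $(*)$.

\emph{Type $B_n'$.} Here $i<n$. By Proposition~\ref{prop GHN}(iii) all long roots are integral, so $T=\{n\}$. Lemma~\ref{lem examples}(1), applied to a factor in which $i$ is the third node, gives $i\le2$.

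\emph{The other groups which are not quasi-split.} By the tables in \cite{Tit}, every distinguished node is one of the following in a suitable Levi factor:
\begin{itemize}
\item a node occurring in Lemma~\ref{lem examples}(3);
\item the middle node of $\mathrm{GL}_2(D)$, with $D$ a non-commutative division algebra;
\item the node $2$ of a form of $C_3$, $D_4$ or $D_5$ of relative rank one, or of the non-split inner form of $E_6$.
\end{itemize}
For $\mathrm{GL}_2(D)$ and $C_3$, the automorphism $\sigma$ fixes no node. Some $\lambda\in W\omega_i$ is negative on exactly one $\alpha_l$, with $l\in T$: take the conjugate which is dominant at a special vertex in $T$, or $-\alpha_1^\vee$ for $C_3$ with $T=\{1,2\}$. So Lemma~\ref{lem special}(2) applies. In the other three cases $\omega_2=\theta^\vee$. There $\sigma$ either fixes no node, or fixes only the branch node and moves all branches. The last assertion of Lemma~\ref{lem special} applies.
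\end{proof}

\subsection{Arbitrary coweights}
\begin{proposition}\label{prop necessary}
Let $G$ be $F$-simple, $\mu\ne0$ ordinary and $K$ not very special. If all classes have excess zero, then $(G,\mu,K)$ occurs in the table.
\end{proposition}

\begin{proof}
First let $f=1$. Every $\omega_i$ with $\alpha_i(\mu)>0$ satisfies the hypotheses of Proposition~\ref{prop fundamental}. This settles type $B_n'$ and the case that $\mu$ is fundamental. Suppose that $\mu-\omega_i-\omega_j$ is dominant, so that $\omega_i+\omega_j$ is not obstructed.

Assume $i\ne j$. In types $A$ and $D$, Proposition~\ref{prop GHN}(ii) applies to the path from $i$ to $j$ and shows that all roots are integral. In type $C_n$, including $B_2$, the levels allowed for $\omega_1$ and for $\omega_n$ are different. Type ${}^2D_n$ reduces to its factor ${}^2A_3$ with $T=\{0,2\}$. In type ${}^2A_{2n-1}$ we have $\omega_i+\omega_j=\theta^\vee$, and $\sigma$ interchanges the two components of $K$, contradicting Lemma~\ref{lem special}.

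So $\mu=m\omega_i$ with $m\ge2$. Lemma~\ref{lem examples}(6) excludes the multiples of line (5). Applied to a factor $D_3$, $D_4$ or ${}^2A_3$, it also excludes those of line (2) with $1<i<n-1$, and of line (3) in types $D_n$ and ${}^2D_n$. For $(C_n,\omega_n)$ with $n\ge3$, use the factor $(C_3,2\omega_3,\{1\})$ from Lemma~\ref{lem examples}(4). As $(C_2,\omega_2)=(B_2,\omega_1)$, only lines (1) and (6) remain.

Now let $f$ be arbitrary. By Lemma~\ref{lem compare}(3), $\sum\mu_j$ occurs in the table. We may assume that at least two $\mu_j$ are non-zero, so the sum belongs to line (1), (6) or (7). Lemma~\ref{lem examples}(1) excludes line (6). It also excludes line (1), through a factor $A_1$ whose roots are not integral. In line (7), it excludes the entries $(\omega_1,\omega_1,\omega_1)$ and $(\omega_1,\omega_2)$. It remains to show that $(\omega_2,\omega_2)$ is obstructed in type $B_n'$ with $n\ge3$.

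For $\lambda=-e_{n-1}-e_n$ there is a reduced decomposition
\[t^\lambda=v\,s_0(s_2\cdots s_{n-1})(s_1\cdots s_{n-2}),\qquad v\in W,\quad\ell(v)=2n-1.\]
Let $w$ have the entries $v$ and $vs_0s_2\cdots s_{n-1}$, so that $\ell(w)=5n-3$. We label the special vertices so that $\sigma(0)$ is $e_1$ in the component of the second entry, and $0$ in all others. For $p=0$, the vector $\eta$ then has the single non-zero entry $\omega_1$. We find $\len(\mu-\eta)=3n-4$. Since $(5n-3)+(3n-4)>8n-8=\pa{2\rho,\mu}$, Lemma~\ref{lem criterion} applies.
\end{proof}

\section{Dimension formulas and closure relations}\label{sec final}

\subsection{Newton strata in deformation spaces}
We return to arbitrary $F$, $G$ and $\mu$. The first lemma is a variant of Viehmann's argument in \cite[Lemma~5.12]{Vie20}.

\begin{lemma}\label{lem formal}
Let $S$ be $Y$ or a scheme as in Corollary~\ref{cor global}. Assume that the closure $Z$ of every irreducible component of every stratum $S^\bb$ meets $S^{\le\bb_0}$, for some $\bb_0\le\bb$ with $\codim S^{\le\bb_0}\ge\ell[\bb_0,\bmax]$. Then, for all $\bb\in B(G,\mu)$, every irreducible component of $S^{\le\bb}$ has codimension $\ell[\bb,\bmax]$ and generic class $\bb$.
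\end{lemma}

\begin{proof}
By (F4), $\dim Z\le\dim S^{\le\bb_0}+\ell[\bb_0,\bb]$. Since $\ell[\bb_0,\bb]+\ell[\bb,\bmax]\le\ell[\bb_0,\bmax]$, we get $\codim S^\bb\ge\ell[\bb,\bmax]$ for all $\bb$. Again by (F4), every component of $S^{\le\bb}$ has codimension at most $\ell[\bb,\bmax]$. So its generic class cannot be smaller than $\bb$, and equality holds.
\end{proof}

\begin{lemma}\label{lem basic}
The closure $Z$ of an irreducible component of $Y^\bb$ meets the basic stratum.
\end{lemma}

\begin{proof}
As $\K$ is connected, the preimage $\mathcal Z\subset\Y$ of $Z$ is stable under $\sigma$-conjugation by $\K$. Choose $x$ for $\bb$ as in (F3), and $h\in G(L)$ with $h^{-1}x\sigma(h)\in\mathcal Z$. Let $\mathcal C$ be the closure of $\I h\K$. Since $\mathcal C/\K$ is proper, the set
\[
\{g\mid c^{-1}g\sigma(c)\in\mathcal Z\text{ for some }c\in\mathcal C\}
\]
is closed in the loop group. It contains $\I x\I$. Hence it contains an element of length zero, which is basic.
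\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm criterion}]
Assume (d). By \eqref{eq excess} and Lemma~\ref{lem basic}, Lemma~\ref{lem formal} applies to $Y$ with $\bb_0$ basic. So $Y^\bb$ is dense in $Y^{\le\bb}$ and of pure codimension $\ell[\bb,\bmax]$. This gives (c) by \eqref{eq excess}. It also gives (b), since density and pure codimension are preserved on passing to a completed local ring.

Clearly (c) implies (d), and (b) implies (a). Finally, (a) shows that $Y^{\bb_0}\subset\overline{Y^\bb}\setminus Y^\bb$ whenever $\bb_0<\bb$. So the dimension increases strictly along every chain. The basic class therefore has no positive excess, which is (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
The condition is necessary by Proposition~\ref{prop necessary}. For sufficiency we check (d). For very special $K$ it is \cite[Thm.~1.1]{Ham20}. For line (5) it is Proposition~\ref{prop GHN}, and for the other lines it is Propositions~\ref{prop A}, \ref{prop min} and \ref{prop B}. Entries $\mu_j=0$ do not affect the variety, by the proof of Lemma~\ref{lem compare}(3).
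\end{proof}

\subsection{Global consequences}
\begin{proof}[Proof of Corollary~\ref{cor global}]
If the triple is good, then \eqref{eq product} and (c) give $\codim S^{\bb}\ge\ell[\bb,\bmax]$ for the class $\bb$ of every closed point. Apply Lemma~\ref{lem formal}, with $\bb_0=\bb$ if $S$ is of finite type, and with $\bb_0$ the class of the closed point if $S$ is local. This proves (1).

In (2), the basic stratum is non-empty. The closure relations show that its codimension is at least the maximal length of a chain in $B(G,\mu)$. Together with equality in \eqref{eq product}, this is condition (d).
\end{proof}

\end{document}
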